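# A strongly dense Tits alternative

Claude

*Autonomous unpublished manuscript*

**Abstract.** A non-abelian free subgroup of a semisimple algebraic group is *strongly dense* if any two non-commuting elements of it generate a Zariski dense subgroup. Breuillard, Green, Guralnick and Tao asked whether every finitely generated Zariski dense subgroup contains one. We prove this for all Zariski dense subgroups of split real semisimple groups, such as $\mathrm{SL}_d(\mathbb Z)$. We also prove it, over any valued field, for every Zariski dense subgroup of a simple group that contains a loxodromic element. In the latter case, two independent random walks generate a strongly dense free subgroup with probability exponentially close to 1, with no moment assumption. Finally, $G(K)$ contains a strongly dense free subgroup for every semisimple group $G$ over every field $K$ that is not algebraic over a finite field.

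## 1. Introduction

Throughout, "dense" means Zariski dense. Semisimple groups are connected and non-trivial, and "simple" means that the absolute Dynkin diagram is connected.

### Previous results

Tits [T] proved that a finitely generated dense subgroup of a semisimple group contains a dense free subgroup. Aoun [A1] proved that two independent random walks with an exponential moment, on a finitely generated linear group that is not virtually solvable, generate a free group with probability $1-O(e^{-cn})$. Density of random subgroups was studied by Rivin [R] and Aoun [A2]. The strongest estimates of that kind are the uniform anti-concentration bounds of Becker and Breuillard [BB]. Such estimates treat one pair of words at a time, and cannot be summed over all pairs of words.

Breuillard, Green, Guralnick and Tao [BGGT] introduced strong density. It says that the free group meets *every* proper algebraic subgroup in a cyclic group. They constructed examples over uncountable algebraically closed fields and posed the following problem.

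> **[BGGT, Problem 1].** Does every finitely generated dense subgroup of a semisimple group contain a strongly dense free subgroup?

The best general existence theorem is due to Breuillard, Guralnick and Larsen [BGL]. It says that $G(K)$ contains such a subgroup if $G$ is split and $K$ is transcendental over $\mathbb Q$, or has transcendence degree at least 2 over $\mathbb F_p$. Their examples over global fields come from division algebras of prime degree. See [LRW, L] for surface groups and 3-manifold groups. I know of no earlier example in $\mathrm{SL}_d(\mathbb Z)$, or even in $\mathrm{SL}_d(\overline{\mathbb Q})$, for general $d$.

### New results

Let $\Omega$ be an algebraically closed field, complete for a non-trivial absolute value. Every non-trivially valued field embeds in such a field. Let $p$ be the characteristic of $\Omega$ if it is positive, and put $p=1$ otherwise.

Let $G$ be a semisimple group over $\Omega$, identified with its $\Omega$-points. Fix a maximal torus $T$ and simple roots $\Pi$. An element $g$ is **loxodromic** if it is conjugate to some $t\in T$ with $|\alpha(t)|>1$ for all $\alpha\in\Pi$. In $\mathrm{SL}_d$ this means that the eigenvalues have distinct absolute values. Put
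$$J_\alpha(g)=\log|\alpha(t)|,\qquad \ell_\alpha(g)=J_\alpha(g)+J_\alpha(g^{-1}).$$
Call $g$ **separated** if $\ell_\alpha(g)/\ell_{\alpha'}(g)\notin p^{\mathbb Z}$ whenever $\alpha,\alpha'$ belong to different simple factors. We use the following hypothesis.

**(H)** Either $G$ is simple, or the characteristic is zero and $G$ has at most one simple factor of rank one.

**Theorem A.** *Let $\Gamma\le G$ be a dense subgroup containing a loxodromic element $\gamma$. Assume that $G$ satisfies (H) or that $\gamma$ is separated. Then there is $h\in\Gamma$ such that, for all large $m$, the elements $\gamma^m$ and $h\gamma^mh^{-1}$ freely generate a strongly dense subgroup.*

For countably supported probability measures $\mu,\mu'$ on a group, let $M_n,M'_n$ be the positions at time $n$ of the two associated independent random walks.

**Theorem B.** *Assume (H). Suppose that the support of each of $\mu,\mu'$ generates a dense subsemigroup of $G$ containing a loxodromic element. Then there are $C,c>0$ such that*
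$$\mathbb P\big(M_n,M_n'\text{ freely generate a strongly dense subgroup}\big)\ge 1-Ce^{-cn}.$$
*In particular, almost surely this holds for all large $n$.*

The hypotheses on loxodromic elements are often automatic.

**Corollary C.**

1. *If $G$ is a split real semisimple group, every dense subgroup of $G(\mathbb R)$ contains a strongly dense free subgroup.*
2. *If $G$ is a quasi-split real group satisfying (H), Theorem B holds whenever the two supports generate dense subgroups of $G(\mathbb R)$. This covers all dense subgroups of $\mathrm{SL}_d(\mathbb Z)$ and $\mathrm{Sp}_{2d}(\mathbb Z)$.*
3. *Let $G$ be simple over any field of characteristic zero, and let $\Gamma$ be a finitely generated dense subgroup. Then $\Gamma$ contains a strongly dense free subgroup, except possibly when all the traces $\operatorname{tr}\operatorname{Ad}\gamma$, $\gamma\in\Gamma$, are totally real algebraic numbers.*

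The next corollary settles the existence question studied in [BGGT, BGL] for all fields and all forms.

**Corollary D.** *Let $G$ be a semisimple group over a field $K$. Then $G(K)$ contains a strongly dense free subgroup if and only if $K$ is not algebraic over a finite field.*

The method also removes the moment assumption from Aoun's theorem in its full generality.

**Theorem E.** *Let $\Gamma$ be a finitely generated linear group, over any field, that is not virtually solvable. If the supports of $\mu$ and $\mu'$ each generate $\Gamma$ as a semigroup, then $M_n,M'_n$ freely generate a free group with probability at least $1-Ce^{-cn}$, for some $C,c>0$.*

Problem 1 is not solved here in full. For instance, $\mathrm{SO}(n,1;\mathbb Z)$ with $n\ge4$ has no loxodromic element in our sense for any absolute value, so Theorem A does not apply to it.

### The method

We show that two loxodromic elements generate a dense subgroup as soon as three of their fixed flags are in general position (§§2–3). General position is a single Zariski open condition on triples of flags, independent of the eigenvalues.

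A free group acts cocompactly on triples of distinct ends of its tree. So for a ping-pong group, finitely many open conditions control all pairs of words at once (§4).

In §5 we show that random walks satisfy these conditions. That argument is a variant of Gouëzel's pivoting technique [Go], which Péneau [Pe] adapted to matrix products. The use of finite families of proximal elements in general position goes back to Abels, Margulis and Soifer [AMS].

## 2. Subgroups containing a generic unipotent element

Let $B=TN$ and $B^-=TN^-$ be the standard opposite Borel subgroups, and let $x_\gamma:\mathbb G_a\to G$ be the root homomorphisms. Write $n\in N$ as $\prod_{\gamma>0}x_\gamma(c_\gamma(n))$ in a fixed order. For $\alpha\in\Pi$, the coordinate $c_\alpha$ is a homomorphism. The common kernel $N_2$ of these homomorphisms is the product of the non-simple positive root groups.

An element $n\in N$ is *regular* if $c_\alpha(n)\ne0$ for all $\alpha\in\Pi$. Regular elements of $N^-$ are defined in the same way. We use the following standard facts, valid for every semisimple group in every characteristic.

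- A regular element of $N$ lies in no Borel subgroup other than $B$ [St].
- A closed connected subgroup lying in no proper parabolic subgroup is semisimple. Indeed, it is reductive by [BT], and it centralizes no non-trivial torus.
- A closed connected subgroup of $N$ normalized by $T$ is the product of the root groups it contains [Bo, 14.4].
- $N$ is generated by the simple root groups. This follows from the previous fact by induction on height: if $\delta$ is the bottom of an $\alpha$-string, the coefficient of $x_{\delta+i\alpha}$ in Chevalley's formula for $[x_\alpha(s),x_\delta(t)]$ is $\pm s^it$.

Call a closed connected subgroup $L\le G$ **admissible** if it contains a regular element of $N$, a regular element of $N^-$, and the image of a strictly dominant cocharacter $\lambda$ of $T$.

**Lemma 2.1.** *Let $L$ be admissible, and put $S=L\cap T$ and $U=L\cap N$.*

*(a) $L$ is semisimple, with maximal torus $S$ and Borel subgroup $SU$.*

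*Write $\Pi_L$ for its simple roots and $y_\delta$ for its root homomorphisms.*

*(b) There are a surjection $\alpha\mapsto\bar\alpha$ from $\Pi$ to $\Pi_L$, powers $q_\alpha\geq 1$ of $p$, and constants $k_\alpha\neq0$ such that*
$$\alpha|_S=q_\alpha\bar\alpha,\qquad c_\alpha(y_{\bar\alpha}(t))=k_\alpha t^{q_\alpha},\qquad c_\alpha\circ y_\beta=0\quad(\beta\in\Pi_L,\ \beta\neq\bar\alpha).$$

*(c) The normalizer of $S$ in $L$ contains a representative of the longest element $w_0$ of the Weyl group of $G$.*

*(d) If $\alpha\mapsto\bar\alpha$ is injective, then $L=G$.*

*Proof.* (a) A parabolic subgroup containing a unipotent element contains a Borel subgroup through that element. So a parabolic subgroup containing $L$ contains both $B$ and $B^-$, and equals $G$. Hence $L$ is semisimple.

The group $S$ is the centralizer of $\lambda$ in $L$. It is therefore connected and contains a maximal torus of $L$, so it is one. Thus $\lambda$ is regular in $L$, and the Borel subgroup it defines is $L\cap B=SU$.

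(b) Comparing coefficients gives the following observation.

**(W)** *Let $f$ be a regular function on $N$ with $f(tnt^{-1})=\chi(t)f(n)$ for $t\in T$, and let $\delta$ be a positive root of $L$. Then $f\circ y_\delta$ is either zero or a monomial whose degree $j$ satisfies $\chi|_S=j\delta$.*

Since $U$ contains a regular element, $c_\alpha\circ y_\beta\ne0$ for some $\beta\in\Pi_L$. By (W), this $\beta$ is unique, and $c_\alpha\circ y_\beta$ is an additive monomial. Its degree is therefore a power of $p$. The map $\alpha\mapsto\bar\alpha$ is onto because the $\alpha|_S$ span $X^*(S)\otimes\mathbb Q$.

(c) A representative of the longest element for $L$ normalizes $Z_G(S)=T$. It takes $\lambda$ to a cocharacter that is negative on $\Pi_L$, hence on $\Pi$ by (b). So it represents $w_0$.

(d) The ranks agree, so $S=T$ and the roots of $L$ are roots of $G$. Then (b) gives $\Pi_L=\Pi$, and $L=G$. ∎

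**Proposition 2.2.** *Assume (H). There is a non-empty Zariski open set $N^\circ\subset N$ of regular elements, stable under conjugation by $T$, such that the only admissible subgroup meeting $N^\circ$ is $G$.*

*Proof.* Let $\alpha,\alpha'\in\Pi$ be adjacent in the Dynkin diagram. Divide $N$ by the root groups other than those of $\alpha,\alpha',\alpha+\alpha'$. Since $\alpha-\alpha'$ is not a root, the relevant structure constant is $\pm1$. So the quotient is the group of matrices
$$\begin{pmatrix}1&c_\alpha&z\\0&1&c_{\alpha'}\\0&0&1\end{pmatrix},$$
where $z$ has weight $\alpha+\alpha'$.

Let $N^1$ be the set of regular elements with $c_\alpha c_{\alpha'}\neq2z$ for every adjacent pair. It is non-empty, open and $T$-stable. Let $L$ be an admissible subgroup meeting $N^1$.

*Step 1: if $\alpha,\alpha'$ are adjacent, then $\bar\alpha\ne\bar\alpha'$.*

Suppose both equal $\beta$. By (W), the other simple root groups of $L$ map trivially to the quotient above. So the image of $U$ is the image of $y_\beta$, and $z(y_\beta(t))=kt^{q_\alpha+q_{\alpha'}}$ for some $k\in\Omega$. We have $2^q=2$ in $\Omega$ for every power $q$ of $p$. Hence the identity $y_\beta(t)^2=y_\beta(2t)$ gives
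$$2z+c_\alpha c_{\alpha'}=4z$$
on $U$. This contradicts $U\cap N^1\neq\emptyset$.

*Step 2: all ratios $q_\alpha/q_{\alpha'}$ are at most $3^{|\Pi|}$.*

In characteristic zero they equal 1. Otherwise the diagram is connected, so it suffices to prove the bound 3 for adjacent roots.

By Step 1 and Lemma 2.1(b), $U$ maps onto the quotient above. So $z$ is a non-trivial homomorphism on the identity component of $U\cap\ker c_\alpha\cap\ker c_{\alpha'}$. This group is a product of root groups of $L$. By (W), $q_\alpha\bar\alpha+q_{\alpha'}\bar\alpha'$ is therefore a multiple of a root of $L$. A root supported on two simple roots has coefficients at most 3, which gives the bound.

*Step 3: up to conjugation by $T$, the group $U$ belongs to a finite list $\mathcal U$ depending only on $G$.*

Fix $\beta\in\Pi_L$. If $c_\gamma\circ y_\beta\neq0$, then by (W) every simple root $\alpha$ in the support of $\gamma$ has $\bar\alpha=\beta$. The support of a root is connected, so $\gamma$ is simple by Step 1. Thus
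$$y_\beta(t)=\prod_{\bar\alpha=\beta}x_\alpha(k_\alpha t^{q_\alpha}).\tag{1}$$
After conjugating by an element of $T$, all the $k_\alpha$ equal 1. Dividing the exponents in (1) by the smallest of them does not change the image of $y_\beta$. By Step 2 this leaves finitely many possibilities. These images generate $U$, which proves the claim.

For $U'\in\mathcal U$, put $T\cdot U'=\bigcup_{t\in T}tU't^{-1}$. Define $N^\circ$ by removing from $N^1$ the closures of those sets $T\cdot U'$ that are not dense in $N$.

*Step 4: if $L$ meets $N^\circ$, then $L=G$.*

Now $T\cdot U$ is dense in $N$. Since $S$ normalizes $U$,
$$\dim N\le\dim U+\dim T-\dim S.$$
By (1), the image of $U$ in $N/N_2$ has dimension $|\Pi_L|=\dim S$. Hence
$$\dim(U\cap N_2)\ge\dim N-\dim T=\dim N_2,$$
and so $N_2\subset L$. By Lemma 2.1(c), $L$ also contains the opposite root groups. Therefore $\gamma^\vee$ is a cocharacter of $S$ for every non-simple positive root $\gamma$.

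Suppose that $\bar\alpha=\bar\alpha'$ with $\alpha\ne\alpha'$. By (H), one of the two, say $\alpha$, has a neighbour $\alpha''$. By Step 1, $\alpha'$ is orthogonal to $\alpha$, so $\alpha'\neq\alpha''$. The root $\gamma=s_\alpha(\alpha'')$ is positive and non-simple, and
$$\langle\alpha,\gamma^\vee\rangle=-\langle\alpha,\alpha''^\vee\rangle>0,\qquad\langle\alpha',\gamma^\vee\rangle=\langle\alpha',\alpha''^\vee\rangle\le0.$$
This is impossible, because $\alpha|_S$ and $\alpha'|_S$ are positively proportional. Lemma 2.1(d) now gives $L=G$. ∎

## 3. Three flags force density

A *flag* is a Borel subgroup, and $G$ acts on the flag variety $X$ by conjugation. For a loxodromic element $g=ctc^{-1}$, with $t$ as in the definition, put $g^+=c\cdot B$ and $g^-=c\cdot B^-$. Then $(g^{-1})^+=g^-$. For every flag $x$ opposite to $g^-$, we have $g^k\cdot x\to g^+$ in the topology given by the absolute value.

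**Lemma 3.1.** *Let $G$ be any semisimple group. Let $u,w$ be loxodromic, with $u^+=B$ and $u^-=B^-$. Suppose that $w^-$ is opposite to both $B$ and $B^-$, and that*
$$w^+=n\cdot B^-=n'\cdot B,\qquad n\in N,\ n'\in N^-.$$
*Then the identity component $L$ of the Zariski closure of $\langle u,w\rangle$ contains $n$, $n'$ and the image of a strictly dominant cocharacter.*

*Proof.* We have $u\in T$. Let $T_u$ be the identity component of the closure of $\langle u\rangle$. The linear form $\chi\mapsto\log|\chi(u)|$ vanishes on the characters that are trivial on $T_u$. So it lies in $X_*(T_u)\otimes\mathbb R$, and it is positive on $\Pi$. Rational approximation gives a strictly dominant cocharacter $\lambda$ of $T_u\subset L$.

We claim that
$$(L\cdot B^-)\cap(N\cdot B^-)=(L\cap N)\cdot B^-.\tag{2}$$
For any linear algebraic group $L$ with a cocharacter $\lambda$, the product $U_L(\lambda)P_L(-\lambda)$ is Zariski open in $L$ [CGP, Proposition 2.1.8]. Here this product is $(L\cap N)(L\cap B^-)$. So $(L\cap N)\cdot B^-$ is a $\lambda$-stable open neighbourhood of $B^-$ in the orbit $L\cdot B^-$.

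If $y$ lies in the left side of (2), then $s\mapsto\lambda(s)\cdot y$ extends to a morphism $\mathbb A^1\to L\cdot B^-$ sending $0$ to $B^-$. So $\lambda(s)\cdot y$ lies in that neighbourhood for some $s\neq0$, and hence so does $y$. This proves (2).

Let $k\to\infty$ through integers with $w^k\in L$. Then $w^k\cdot B^-\to w^+=n\cdot B^-$. The cell $N\cdot B^-\cong N$ is open. So by (2), for large $k$ we have $w^k\cdot B^-=n_k\cdot B^-$ with $n_k\in L\cap N$ and $n_k\to n$. Thus $n\in L$. Exchanging $B$ and $B^-$ gives $n'\in L$. ∎

Now assume (H). Let $Z$ be the set of flags that can be written both as $n\cdot B^-$ with $n\in N^\circ$, and as $n'\cdot B$ with $n'\in N^-$ regular. It is a non-empty open subset of $X$. Since $G$ is transitive on pairs of opposite flags, the constructible set
$$G\cdot\big(\{B\}\times\{B^-\}\times Z\big)$$
is dense in $X^3$. Call a triple **generic** if it lies in the Zariski interior of this set. Generic triples form a non-empty $G$-invariant open set, and their entries are pairwise opposite.

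Lemma 3.1 and Proposition 2.2 give the following criterion.

**Theorem 3.2.** *Assume (H). If $u,w$ are loxodromic and the triples $(u^+,u^-,w^+)$ and $(u^+,u^-,w^-)$ are generic, then $\langle u,w\rangle$ is dense in $G$.* ∎

## 4. Ping-pong with control on triples

In §§4–5 we work with the following data.

- $V$ is an $\Omega$-vector space of finite dimension at least 2, with a non-degenerate symmetric or skew-symmetric bilinear form $\langle\cdot,\cdot\rangle$.
- $G$ is a group acting linearly on $V$ and preserving the form.
- $X\subset\mathbb P(V)$ is an irreducible closed $G$-stable subvariety that spans $V$.
- $\mathcal O\subset X^3$ is a non-empty $G$-invariant Zariski open set.

An element $g$ is *proximal* if it has a simple eigenvalue whose absolute value exceeds all the others. Write $g^+$ for the corresponding eigenline. The adjoint of $g$ is $g^{-1}$, which is therefore also proximal. With $g^-=(g^{-1})^+$, suitable scalar multiples of $g^m$ converge to the rank one map $\langle g^-,\cdot\rangle g^+$.

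**The main example.** Let $G$ be semisimple and satisfy (H). Let $V$ be the irreducible module whose highest weight $2\rho$ is the sum of the positive roots. It is self-dual, so it carries a form as above.

Sending a Borel subgroup to its fixed line is a bijective morphism from the flag variety onto a closed orbit $X\subset\mathbb P(V)$. This map and its Cartesian powers are Zariski homeomorphisms, so we identify the two sets. Opposite flags give non-orthogonal lines. Let $\mathcal O$ be the set of generic triples.

Here an element is proximal exactly when it is loxodromic, and the two meanings of $g^\pm$ agree. To see this, conjugate its semisimple part to $t\in T$ with $|\alpha(t)|\ge1$ for all $\alpha\in\Pi$. If equality holds for some $\alpha$, the weights $2\rho$ and $s_\alpha(2\rho)$ both give eigenvalues of maximal absolute value. Otherwise $Z_G(t)=T$, the element is semisimple, and the weight $2\rho$ strictly dominates.

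We return to the general setting. Fix a basis of $V$. Use the Hermitian norm if $\Omega=\mathbb C$, and the maximum norm otherwise. Represent points of $\mathbb P(V)$ by unit vectors, and use the complete metric $d(x,y)=\|x\wedge y\|$. Two points at distance at most $r$ have unit representatives at distance at most $\sqrt2\,r$ [A1, §5]. Let $D(z,r)$ denote the closed ball.

Given $r>0$, write
$$g:z\to z'$$
if $g$ maps $D(z,r)$ into $D(z',r/2)$ and is $\frac12$-Lipschitz on $D(z,r)$. These arrows can be composed.

**Lemma 4.1.** *Let $\varepsilon>0$. For every sufficiently small $r>0$ there is $\delta>0$ with the following property. Let $x,y,z\in X$ and $g,h\in G$. Suppose that a scalar multiple of $g$ is within $\delta$ of $\langle y,\cdot\rangle x$, and that $|\langle y,hz\rangle|\ge\varepsilon\|h\|$. Then $gh:z\to x$.*

*Proof.* Rescale the operators so that $\|h\|=1$ and $gh$ becomes $A=\langle y,h\,\cdot\rangle x+A'$ with $\|A'\|\le\delta$. If $r$ is small, every unit vector $v\in D(z,r)$ has $|\langle y,hv\rangle|\ge\varepsilon/2$. For $\delta\le\varepsilon/4$ this gives $\|Av\|\ge\varepsilon/4$. Hence, on $D(z,r)$,
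$$d(Av,x)\le4\delta/\varepsilon,\qquad d(Av,Av')\le16\varepsilon^{-2}\,\|{\wedge^2}A\|\,d(v,v').$$
Finally $\|{\wedge^2}A\|=O(\delta)$, since $A$ is within $\delta$ of a rank one map of bounded norm. ∎

Call a pair $(a,b)\in G^2$ **Schottky** if there is $r>0$, and for each of the four letters $s\in\{a^{\pm1},b^{\pm1}\}$ there are $z_s\in X$ and $g_s\in G$, such that the following hold.

- **(S1)** $g_s^{-1}s\,g_t:z_t\to z_s$ whenever $t\neq s^{-1}$.
- **(S2)** The sets $C_s=g_s(D(z_s,r)\cap X)$ satisfy $C_s\times C_{s'}\times C_{s''}\subset\mathcal O$ for any three distinct letters.

**Proposition 4.2.** *A Schottky pair freely generates a free group. In the main example this group is strongly dense.*

*Proof.* First suppose that $g:z\to z$ with $z\in X$. The iterates of $z$ converge to a fixed point $x\in X\cap D(z,r/2)$. Rescale $g$ so that it fixes the vector $x$. Applying the Lipschitz bound to $x$ and $x+tv$, and letting $t\to0$, gives
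$$\|x\wedge gv\|\le\tfrac12\|x\wedge v\|.$$
So $g$ has norm at most $\frac12$ on $V/\Omega x$. It is therefore proximal, with $g^+=x$.

By (S1), it follows that every cyclically reduced non-empty word $g_0$ is proximal, and that $g_0^+\in C_s$ where $s$ is its first letter. In particular $g_0\neq1$. So $F=\langle a,b\rangle$ is free on $a,b$.

Write any $g\in F\setminus\{1\}$ in reduced form as $hg_0h^{-1}$, with $g_0$ cyclically reduced. Its attracting end in the Cayley tree is the infinite reduced word $g^\infty=hg_0g_0\cdots$. Since $sC_t\subset C_s$ for $t\ne s^{-1}$, the point $g^+=hg_0^+$ lies in $C_s$, where $s$ is the first letter of $g^\infty$.

Suppose that $g_1,g_2,g_3\in F\setminus\{1\}$ have distinct attracting ends. Conjugate them by one element of $F$ so that the centre of the tripod spanned by these ends is the identity vertex. The three ends then begin with distinct letters. By (S2) and the invariance of $\mathcal O$,
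$$(g_1^+,g_2^+,g_3^+)\in\mathcal O.$$

If $u,w\in F$ do not commute, the attracting ends of $u,u^{-1},w,w^{-1}$ are distinct. In the main example, Theorem 3.2 then shows that $\langle u,w\rangle$ is dense. ∎

## 5. Random walks give Schottky pairs

Say that a countably supported probability measure $\mu$ on $G$ has **property (P)** if the following holds for some $k\ge1$. The support of $\mu^{*k}$ contains a proximal element $\gamma$ with $\gamma^\pm\in X$, and, if $\Delta$ is the semigroup generated by this support, both $\Delta\gamma^+$ and $\Delta^{-1}\gamma^-$ are dense in $X$.

**Theorem 5.1.** *If $\mu$ and $\mu'$ have property (P), then $(M_n,M'_n)$ is Schottky with probability at least $1-Ce^{-cn}$, for some $C,c>0$.*

*Proof.* **Step 1: points in general position.** Choose a polynomial $f$ on $V^4$, homogeneous of the same degree $d\ge1$ in each variable, with two properties. It is not identically zero on $X^4$. It vanishes at every point of $X^4$ for which some ordered triple of entries, taken from distinct positions, lies outside $\mathcal O$.

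Let $E$ be the space of restrictions of degree $d$ forms to the cone over $X$, and put $e=\dim E$. Give $E^{\otimes j}$ the supremum norm over $j$-tuples of unit vectors in this cone.

Choose points $\xi_i\in\Delta\gamma^+$ and $\eta_i\in\Delta^{-1}\gamma^-$, for $1\le i\le60e$, such that:

- no non-zero element of $E$ vanishes at $e$ of the $\xi_i$, or at $e$ of the $\eta_i$;
- $\langle\eta_i,\xi_j\rangle\neq0$ for all $i,j$.

This is possible because these are non-empty Zariski open conditions. Choose lists $(\xi_i')$ and $(\eta_i')$ for $\mu'$ in the same way.

By equivalence of norms on $E$, there is $\varepsilon_0>0$ such that every $\varphi\in E$ satisfies $|\varphi|\ge\varepsilon_0\|\varphi\|$ at all but at most $e$ entries of each list. Let $z_1,\dots,z_j$ be independent, each a uniformly random entry of one of the four lists. For every $\varphi\in E^{\otimes j}$,
$$\mathbb P\Big(|\varphi(z_1,\dots,z_j)|\ge\tfrac12\varepsilon_0^j\|\varphi\|\Big)\ge1-\frac j{60}.\tag{3}$$
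Indeed, start from a tuple at which $|\varphi|\ge\frac12\|\varphi\|$, and replace its entries by $z_1,\dots,z_j$ one at a time.

For sufficiently small $\varepsilon,r>0$, this has two consequences.

**(i)** For every $h\in G$, we have $|\langle z_1,hz_2\rangle|\ge\varepsilon\|h\|$ with probability at least $1-2/60$.

**(ii)** For all $h_1,\dots,h_4\in G$, the function $f(h_1\,\cdot,\dots,h_4\,\cdot)$ has no zero on $\prod_i(D(z_i,r)\cap X)$ with probability at least $1-4/60$.

For (i), apply (3) to $\langle x,hy\rangle^d$. Since $X$ spans $V$, the quantity $\sup_{x,y\in X}|\langle x,hy\rangle|$ defines a norm on $\operatorname{End}V$, equivalent to the operator norm. For (ii), use (3) and the uniform equicontinuity of the unit ball of the finite-dimensional space $E^{\otimes4}$.

Decrease $\varepsilon$ so that all $|\langle\eta_i,\xi_j\rangle|$ and $|\langle\eta'_i,\xi'_j\rangle|$ are at least $\varepsilon$. Then fix $r$ and $\delta$ for which (ii) and Lemma 4.1 hold.

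**Step 2: a contracting monoid.** Write $\xi_i=u_i\gamma^+$ and $\eta_i=v_i^{-1}\gamma^-$ with $u_i,v_i\in\Delta$. Put $\gamma_i=u_i\gamma^{m_i}v_i$. For large $m_i$, scalar multiples of $\gamma_i$ and $\gamma_i^{-1}$ are within $\delta$ of $\langle\eta_i,\cdot\rangle\xi_i$ and $\langle\xi_i,\cdot\rangle\eta_i$ respectively. Since $\gamma\in\operatorname{supp}\mu^{*k}$, we can choose the $m_i$ so that all the $\gamma_i$ lie in the support of a single power $\mu^{*l}$.

By Lemma 4.1,
$$\gamma_i:\xi_j\to\xi_i,\qquad\gamma_i^{-1}:\eta_j\to\eta_i\qquad\text{for all }i,j.\tag{4}$$
Let $\Sigma$ consist of the identity and all $g\in G$ such that, for every $j$, there are $i,i'$ with $g:\xi_j\to\xi_i$ and $g^{-1}:\eta_j\to\eta_{i'}$. This set is closed under products and contains every $\gamma_i$.

If $I,J$ are independent uniform indices, then
$$\mathbb P(\gamma_Ih\gamma_J\in\Sigma)\ge\tfrac12\qquad\text{for every }h\in G.\tag{5}$$
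Indeed, by (i) and Lemma 4.1, with probability at least $1-4/60$ we have both $\gamma_Ih:\xi_J\to\xi_I$ and $\gamma_J^{-1}h^{-1}:\eta_I\to\eta_J$. Composing with (4) gives (5).

Define $\gamma_i'$ and $\Sigma'$ for $\mu'$ in the same way.

**Step 3: a normal form for the walk.** Let $\nu$ be the law of $\gamma_I$. For some $\kappa\in(0,1)$ and some probability measure $\nu_1$,
$$\mu^{*10l}=\kappa\,\nu^{*10}+(1-\kappa)\nu_1.$$
Cut the walk into blocks of length $10l$, and sample each block using this decomposition. There is $c_0>0$ such that, outside an event of exponentially small probability, at least $K=\lfloor c_0n\rfloor$ blocks are of the first kind.

Condition on the kinds of all the blocks, and on everything except the indices in the first $K$ blocks of the first kind. Then
$$M_n=w_0\,\gamma_{I_1}w_1\gamma_{I_2}\cdots w_{m-1}\gamma_{I_m}\,w_m,\tag{6}$$
where $m=10K$, the $w_j$ are known, and the $I_j$ are independent and uniform. Call $w_j$ *bad* if $0<j<m$ and $w_j\notin\Sigma$. The $w_j$ inside a block equal the identity, so fewer than $K$ are bad.

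While a bad $w_j$ exists, take the first one and reveal $I_j$ and $I_{j+1}$. Regard
$$w_{j-1}\,\gamma_{I_j}w_j\gamma_{I_{j+1}}\,w_{j+1}$$
as a single known factor, and renumber. This decreases $m$ by 2. The positions revealed depend only on data already known. So the unrevealed indices remain conditionally independent and uniform.

This operation never increases the number of bad factors. It decreases that number whenever $\gamma_{I_j}w_j\gamma_{I_{j+1}}\in\Sigma$. To see this, note that if one of $w_{j\pm1}$ is bad or is an end factor, the number decreases in any case. Otherwise the new factor is a product of three elements of $\Sigma$.

By (5), each operation decreases the number of bad factors with conditional probability at least $\frac12$. The probability that a bad factor remains after $4K$ operations is therefore at most
$$\mathbb P\big(\mathrm{Bin}(4K,\tfrac12)<K\big)\le e^{-K/2}.$$

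Thus, outside an event of exponentially small probability, we reach an expression (6) with $m\ge2K$, with $w_1,\dots,w_{m-1}\in\Sigma$, and with conditionally independent uniform indices. Do the same, independently, for $M_n'$.

**Step 4: revealing from the outside in.** Put $a=M_n$ and $b=M'_n$. In each of $K$ rounds, reveal the first and last unrevealed indices $I,J$ of $a$, and the first and last unrevealed indices $I',J'$ of $b$. In a given round we can write
$$a=g_a\,\gamma_I\,\sigma\,\gamma_J\,g_{a^{-1}}^{-1},\qquad b=g_b\,\gamma'_{I'}\,\sigma'\,\gamma'_{J'}\,g_{b^{-1}}^{-1}.$$
The four elements $g_s$ are known before the round. Moreover $\sigma\in\Sigma$ and $\sigma'\in\Sigma'$, whatever the remaining indices are. Put
$$z_a=\xi_I,\qquad z_{a^{-1}}=\eta_J,\qquad z_b=\xi'_{I'},\qquad z_{b^{-1}}=\eta'_{J'}.$$

Call the round *successful* if $f$ has no zero on $\prod_sg_s(D(z_s,r)\cap X)$ and
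$$|\langle z_s,g_s^{-1}g_tz_t\rangle|\ge\varepsilon\|g_s^{-1}g_t\|\qquad\text{for all }s\neq t.\tag{7}$$
By (i) and (ii), the conditional probability of failure is at most $(12\cdot2+4)/60<\frac12$. So some round succeeds with probability at least $1-2^{-K}$.

In a successful round, (S2) holds by the choice of $f$. To check (S1), let $t\ne a^{-1}$. By (7) and Lemma 4.1, $\gamma_Jg_{a^{-1}}^{-1}g_t:z_t\to\xi_J$. By (4), $\gamma_I\sigma:\xi_J\to\xi_I$. Hence $g_a^{-1}ag_t:z_t\to z_a$.

Similarly, for $t\neq a$ we have $\gamma_I^{-1}g_a^{-1}g_t:z_t\to\eta_I$ and $\gamma_J^{-1}\sigma^{-1}:\eta_I\to\eta_J$. This gives (S1) for the letter $a^{-1}$. The same argument applies to $b^{\pm1}$. ∎

## 6. Proofs of the theorems

### Proof of Theorem B

Use the main example. Some $\mu^{*k}$ has a loxodromic element in its support. The semigroup $\Delta$ generated by this support contains the $k$-th power of every element of the semigroup generated by $\operatorname{supp}\mu$. The $k$-th power map of $G$ is dominant, so $\Delta$ is dense. Thus $\mu$ has property (P), and so does $\mu'$.

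Now apply Theorem 5.1 and Proposition 4.2. The almost sure statement follows from the Borel–Cantelli lemma. ∎

### Proof of Theorem A

*Suppose first that (H) holds.* Require that every ordered triple drawn from $\gamma^+,\gamma^-,h\gamma^+,h\gamma^-$ be generic. This is a Zariski open condition on $h$. It is non-empty because $G$ is transitive on pairs of opposite flags. So some $h\in\Gamma$ satisfies it.

Put $a=\gamma^m$ and $b=h\gamma^mh^{-1}$, and take $z_s=s^+$ and $g_s=1$. Condition (S2) holds for small $r$. By Lemma 4.1, (S1) then holds for large $m$. Apply Proposition 4.2.

*Now suppose that $\gamma$ is separated.* Freeness and density lift through isogenies, so we may assume that $G=\prod G_i$ is adjoint, with each $G_i$ simple. Choose $h$ satisfying the condition above in every factor. For large $m$, the group $F=\langle a,b\rangle$ projects isomorphically onto a strongly dense subgroup of each $G_i$. All its non-trivial elements are loxodromic.

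We claim that, for large $m$, they are all separated. The estimate needed is of the kind used by Benoist [Be]. Consider an irreducible module with strictly dominant highest weight. As $m\to\infty$, each letter $s$ acts on it as $\theta_s(\pi_s+o(1))$. Here $\theta_s$ is the top eigenvalue of $s$, and $\pi_s$ is a rank one projection independent of $m$. By oppositeness of the flags, $\pi_s\pi_t\neq0$ for $t\neq s^{-1}$.

So $s$ maps a small fixed cone around the image of $\pi_t$ into the corresponding cone around the image of $\pi_s$. On the first cone it multiplies norms by $|\theta_s|$, up to a bounded factor. Also $\|s\|=O(|\theta_s|)$. Therefore the logarithm of the spectral radius of a cyclically reduced word $g=s_1\cdots s_j$ is
$$\sum_i\log|\theta_{s_i}|+O(j),$$
uniformly in $g$ and in large $m$. Strictly dominant weights span $X^*(T)\otimes\mathbb R$, so $J_\alpha(g)=\sum_iJ_\alpha(s_i)+O(j)$ for each $\alpha$. Adding the same formula for $g^{-1}$ gives
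$$\ell_\alpha(g)=j\,\big(m\,\ell_\alpha(\gamma)+O(1)\big).$$
Since $p^{\mathbb Z}$ is closed in $(0,\infty)$, the claim follows.

Let $u,w\in F$ be non-commuting. As in the proof of Proposition 4.2, the triples $(u^+,u^-,w^\pm)$ are generic in every factor. After a conjugation, Lemma 3.1 shows that the identity component $L$ of the closure of $\langle u,w\rangle$ is admissible. Replacing $u$ by a power, we have $u\in S=L\cap T$.

The group $L$ projects onto each $G_i$, so $S$ projects onto a maximal torus of each $G_i$. Hence $\alpha\mapsto\bar\alpha$ is injective on the simple roots of each factor.

Suppose that $\bar\alpha=\bar\alpha'$ for roots in different factors. Then $J_\alpha(u)/J_{\alpha'}(u)=q_\alpha/q_{\alpha'}$. The same holds for $u^{-1}$, because its dominant conjugate $w_0u^{-1}w_0^{-1}$ lies in $S$ by Lemma 2.1(c). So $\ell_\alpha(u)/\ell_{\alpha'}(u)\in p^{\mathbb Z}$, contradicting the claim. Lemma 2.1(d) now gives $L=G$. ∎

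### Proof of Theorem E

We use the same reduction as [A1, §2.2], a theorem of Margulis and Soifer [MS, Theorem 2]. It gives a representation of $\Gamma$ on a space $W$ of dimension at least 2 over a local field, with three properties:

- it is absolutely strongly irreducible;
- its image contains a proximal element;
- the Zariski closure $G$ of its image has semisimple identity component $G^0$.

It suffices to treat the image, which we again call $\Gamma$. Put $\Gamma^0=\Gamma\cap G^0$.

As in [T], we first find $\gamma\in\Gamma^0$ with both $\gamma$ and $\gamma^{-1}$ proximal on $W$. Let $g\in\Gamma^0$ be proximal. Along a subsequence, and after rescaling, $g^m$ tends to a rank one map $\pi$, and $g^{-m}$ tends to some $A\ne0$. The rescaled elements $g^mhg^{-m}h'$ and their inverses then tend to $\pi hAh'$ and $h'^{-1}\pi h^{-1}A$. By irreducibility, the traces of these two maps are non-zero regular functions of $(h,h')\in G^0\times G^0$. Choose $h,h'\in\Gamma^0$ at which neither vanishes. Both limits then have rank one and non-zero trace, so they are proximal. Take $\gamma=g^mhg^{-m}h'$ with $m$ large in the subsequence.

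Extend scalars to $\Omega$. Each Borel subgroup of $G^0$ fixes a unique line in $W$ and a unique line in $W^*$. The tensor products of these lines form a closed $G^0$-orbit $X_0\subset\mathbb P(\operatorname{End}W)$, which is $G$-stable.

Let $V$ be the span of $X_0$, divided by the radical of the trace form on this span. The points of $X_0$ are isotropic, and opposite Borel subgroups give non-orthogonal points. So $\dim V\ge2$, and $X_0$ maps onto a closed $G$-stable $G^0$-orbit $X$ that spans $V$. Put $\mathcal O=X^3$.

The elements $\gamma^{\pm1}$ are proximal on $\operatorname{End}W$. Their attracting lines are highest weight lines, so they lie in $X_0$. Hence $\gamma$ is proximal on $V$, with $\gamma^\pm\in X$.

Choose $k$ with $\gamma\in\operatorname{supp}\mu^{*k}$. The semigroup generated by this support contains all $k$-th powers of elements of $\Gamma^0$, so its closure contains $G^0$. Thus $\mu$ has property (P), and likewise $\mu'$. Theorem 5.1 and Proposition 4.2 finish the proof. ∎

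## 7. Proofs of the corollaries

We use two known results about a real semisimple group $G$.

- Every dense subsemigroup of $G(\mathbb R)$ contains an $\mathbb R$-regular element, that is, one whose Jordan projection lies in the open Weyl chamber (Benoist–Labourie [BL], Prasad [Pr]).
- The smallest closed cone containing the Jordan projections of a dense subgroup has non-empty interior (Benoist [Be]).

If $G$ is quasi-split, no absolute root is trivial on a maximal split torus. So $\mathbb R$-regular elements are loxodromic in our sense.

### Proof of Corollary C

(1) By Benoist's theorem, some element has a Jordan projection outside the walls and outside the finitely many hyperplanes $\ell_\alpha=\ell_{\alpha'}$, where $\alpha,\alpha'$ lie in different factors. It is loxodromic and separated, so Theorem A applies.

(2) This follows from the first result above and Theorem B.

(3) Suppose that $\tau=\operatorname{tr}\operatorname{Ad}\gamma$ is not a totally real algebraic number. Choose a finitely generated field over which $G$ and the elements of $\Gamma$ are defined. Embed it in $\mathbb C$ so that $\tau\notin\mathbb R$.

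Let $\mathfrak r\ne0$ be the Lie algebra of the real Zariski closure of $\Gamma$ in $G(\mathbb C)$. The complex subspaces $\mathfrak r+i\mathfrak r$ and $\mathfrak r\cap i\mathfrak r$ are $\Gamma$-invariant, so they are ideals of the simple Lie algebra $\mathfrak g$. If $\mathfrak r\cap i\mathfrak r=0$, then $\Gamma$ preserves the real form $\mathfrak r$ of $\mathfrak g$, and $\tau$ is real. Hence $\mathfrak r=\mathfrak g$.

So $\Gamma$ is dense in $G(\mathbb C)$ viewed as a real group, and it contains an $\mathbb R$-regular element. Such an element is loxodromic over $\Omega=\mathbb C$. Apply Theorem A. ∎

### Proof of Corollary D

If $K$ is algebraic over a finite field, then $G(K)$ is locally finite.

Otherwise we may assume that $K$ is finitely generated and infinite. Then $G(K)$ is dense, and $G$ has a maximal torus $T$ defined over $K$ [Bo, 18.2–18.3]. By Theorem A, it suffices to find an absolute value for which $T(K)$ contains a separated loxodromic element.

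The field $K$ is a finite separable extension of a field $K_0$ of the form $\mathbb Q$ or $F(x)$. Let $E\supset K$ be a finite Galois extension of $K_0$ that splits $T$.

Some prime of $R=\mathbb Z$, respectively $R=F[x]$, splits completely in $E$. Indeed, let $P\in R[Y]$ be the minimal polynomial of an integral primitive element. By Euclid's argument, infinitely many primes divide values of $P$ on $R$. By Hensel's lemma, any such prime that does not divide the discriminant splits completely.

Let $|\cdot|$ be an absolute value of $E$ above this prime. Its Galois conjugates are pairwise inequivalent. By weak approximation there is $\theta\in E$ with $|\theta|>1$ and $|\sigma\theta|=1$ for all $\sigma\neq1$ in $\operatorname{Gal}(E/K)$. For a cocharacter $\lambda$ of $T$, put
$$t=\prod_{\sigma\in\operatorname{Gal}(E/K)}\sigma(\lambda(\theta))\in T(K).$$
Then $|\alpha(t)|=|\theta|^{\langle\alpha,\lambda\rangle}$ for every root $\alpha$.

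Take $\lambda=\sum_im_i\lambda_i$, where $\lambda_i$ is the sum of the positive coroots of the $i$-th simple factor over $E$. Choose the positive integers $m_i$ so that $m_i/m_j\notin p^{\mathbb Z}$ for $i\ne j$. Then $t$ is loxodromic, and $\ell_\alpha(t)=4m_i\log|\theta|$ for each simple root $\alpha$ of the $i$-th factor. So $t$ is separated. ∎

## References

[A1] R. Aoun, *Random subgroups of linear groups are free*, Duke Math. J. 160 (2011); arXiv:1005.3445.

[A2] R. Aoun, *Transience of algebraic varieties in linear groups and application to generic Zariski density*, arXiv:1103.0944.

[AMS] H. Abels, G. Margulis, G. Soifer, *Semigroups containing proximal linear maps*, Israel J. Math. 91 (1995).

[BB] O. Becker, E. Breuillard, *Uniform spectral gaps, non-abelian Littlewood–Offord and anti-concentration for random walks*, arXiv:2512.15364.

[Be] Y. Benoist, *Propriétés asymptotiques des groupes linéaires*, Geom. Funct. Anal. 7 (1997).

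[BL] Y. Benoist, F. Labourie, *Sur les difféomorphismes d'Anosov affines à feuilletages stable et instable différentiables*, Invent. Math. 111 (1993).

[Bo] A. Borel, *Linear Algebraic Groups*, 2nd ed., Springer, 1991.

[BT] A. Borel, J. Tits, *Éléments unipotents et sous-groupes paraboliques de groupes réductifs I*, Invent. Math. 12 (1971).

[BGGT] E. Breuillard, B. Green, R. Guralnick, T. Tao, *Strongly dense free subgroups of semisimple algebraic groups*, Israel J. Math. 192 (2012); arXiv:1010.4259.

[BGL] E. Breuillard, R. Guralnick, M. Larsen, *Strongly dense free subgroups of semisimple algebraic groups II*, arXiv:2212.08114.

[CGP] B. Conrad, O. Gabber, G. Prasad, *Pseudo-reductive Groups*, 2nd ed., Cambridge University Press, 2015.

[Go] S. Gouëzel, *Exponential bounds for random walks on hyperbolic spaces without moment conditions*, Tunisian J. Math. 4 (2022).

[L] R. Lee, *Strongly dense representations of hyperbolic 3-manifold groups*, arXiv:2401.08007.

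[LRW] D. Long, A. Reid, M. Wolff, *Most Hitchin representations are strongly dense*, arXiv:2202.09306.

[MS] G. Margulis, G. Soifer, *Maximal subgroups of infinite index in finitely generated linear groups*, J. Algebra 69 (1981).

[Pe] A. Péneau, *Limit theorems for a strongly irreducible product of independent random matrices under optimal moment assumptions*, arXiv:2408.11474.

[Pr] G. Prasad, *ℝ-regular elements in Zariski-dense subgroups*, Quart. J. Math. 45 (1994).

[R] I. Rivin, *Zariski density and genericity*, Int. Math. Res. Not. (2010).

[St] R. Steinberg, *Regular elements of semisimple algebraic groups*, Publ. Math. IHÉS 25 (1965).

[T] J. Tits, *Free subgroups in linear groups*, J. Algebra 20 (1972).
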